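\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CL}{\operatorname{CL}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\dehn}{\operatorname{Dehn}}
\newcommand{\NP}{\mathbf{NP}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\theenumi}{\roman{enumi}}

\title[Conjugator length and Higman embeddings]{Conjugator length, annular Dehn functions and Higman embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Higman embedding theorem that preserves the geometry and the complexity of the conjugacy problem. Every finitely generated, recursively presented group $G$ embeds, without distortion and without new conjugacies, in a finitely presented group $H$ with $\CL_G\preceq\CL_H\preceq\CL_G+n^2$ whose word and conjugacy problems are polynomial-time equivalent to those of $G$. We deduce a polynomial-time solution to Collins' embedding problem and an analogue, for annular Dehn functions, of the Birget--Ol'shanskii--Rips--Sapir theorem. We also show that the literal analogue is false: there is a finitely presented group with polynomial-time conjugacy problem that embeds in no finitely presented group with polynomial annular Dehn function.
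\end{abstract}

\maketitle

\section{Introduction}

The word problem of a finitely presented group is measured geometrically by its Dehn function, and the conjugacy problem by its conjugator length function and annular Dehn function. For the word problem, the relation between geometry and computation is understood. Birget, Ol'shanskii, Rips and Sapir \cite{BORS} proved that a finitely generated group has word problem in $\NP$ if and only if it embeds in a finitely presented group with polynomially bounded Dehn function. Here we take up the corresponding question for conjugacy.

The \emph{conjugator length function} $\CL_G(n)$ of a finitely generated group $G$ is the least $N$ such that any two conjugate words $u,v$ with $|u|+|v|\le n$ are conjugate by a word of length at most $N$. If $G$ is finitely presented, its \emph{annular Dehn function} $\Ann_G(n)$, due to Brick and Corson \cite{BC}, is the least $N$ such that each such pair has a conjugator $w$ for which $w^{-1}uwv^{-1}$ has area at most $N$. These are related to the Dehn function by
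\begin{equation}\label{e:BC}
\dehn_G(n)+\CL_G(n)\ \preceq\ \Ann_G(n)\ \le\ \dehn_G(2\CL_G(n)+n);
\end{equation}
see \cite{BC,BRS}. Bridson and Riley \cite{BR} used snowflake groups to show that the exponents of both functions are dense in $[2,\infty)$. Gillis and Wagner \cite{GW1,GW2} obtained many more finitely presented examples from $S$-machines, and the conjugator length functions of finitely generated groups are classified in \cite{GMO,Va}.

Our main theorem starts from an arbitrary recursively presented group and makes it finitely presented while keeping control of conjugacy. A subgroup $G<H$ is \emph{Frattini embedded} if elements of $G$ that are conjugate in $H$ are conjugate in $G$. We call it \emph{conjugacy-undistorted} if there is a constant $C$ such that, whenever $w\in H$ conjugates $g\in G$ to $g'\in G$, so does some $\gamma\in G$ with $|\gamma|_G\le C|w|_H$. Retracts and undistorted malnormal subgroups have this stronger property.

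\begin{theorem}\label{t:main}
Every finitely generated, recursively presented group $G$ is an undistorted, conjugacy-undistorted subgroup of a finitely presented group $H$ with the following properties.
\begin{enumerate}
\item $\CL_G(n)\preceq\CL_H(n)\preceq\CL_G(n)+n^2$.
\item The word problems of $G$ and $H$ are polynomial-time Turing equivalent, and so are their conjugacy problems.
\item If the word problem of $G$ is in $\NP$, then $\dehn_H$ is polynomially bounded. If the conjugacy problem of $G$ is in $\NP$, then so is that of $H$.
\end{enumerate}
\end{theorem}

Clapham \cite{Cl} showed that Higman's embedding \cite{Hi} can be made to preserve solvability of the word problem. Collins asked the same question about the conjugacy problem, and Ol'shanskii and Sapir answered it positively in their memoir \cite{OS}. Theorem~\ref{t:main} contains their result and extends it from solvability to complexity.

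\begin{corollary}
A finitely generated group has conjugacy problem in $\PP$ (respectively $\NP$) if and only if it Frattini embeds in a finitely presented group with polynomially bounded Dehn function and conjugacy problem in $\PP$ (respectively $\NP$).
\end{corollary}

Combining Theorem~\ref{t:main} with \eqref{e:BC} gives the conjugacy counterpart of \cite{BORS}.

\begin{theorem}\label{t:ann}
A finitely generated group is a conjugacy-undistorted subgroup of a finitely presented group with polynomially bounded annular Dehn function if and only if its word problem is in $\NP$ and its conjugator length function is polynomially bounded.
\end{theorem}

A polynomial annular Dehn function puts the conjugacy problem in $\NP$, so one might expect membership in $\NP$ to be the right condition in Theorem~\ref{t:ann}. It is not, even if arbitrary embeddings are allowed.

\begin{theorem}\label{t:no}
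For every recursive function $f$ there is a finitely presented group, with polynomially bounded Dehn function and conjugacy problem in $\PP$, that embeds in no finitely presented group $\Gamma$ with $\Ann_\Gamma\preceq f$.
\end{theorem}

Thus, when the word problem is easy, large van Kampen diagrams can always be removed by enlarging the group. When the conjugacy problem is easy, large annular diagrams may survive in every overgroup.

\subsection*{Outline}
The group $H$ is the colimit of a polygon of groups. Its vertex groups encode a machine, described in Section~\ref{s:machine}, whose closed computations output the relations of $G$. One vertex group also contains $G\times F(\Theta)$, where $\Theta$ is the set of rules. Passing a closed computation around the polygon kills its output, and so $H$ is finitely presented (Section~\ref{s:group}). This is a form of Higman's rope trick \cite{Hi} and of the hub constructions in \cite{SBR,BORS}.

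The difficulty is that conjugacy in such a group can involve harder questions about $G$ than conjugacy, for example whether $c^{-m}gc^m=g'$ for some $m$. These come from periodic computations that use only part of the machine. We arrange that a cycle of rules with non-trivial output must empty every tape at some moment. It then involves the whole machine, and its output is determined by its first and last configurations. Section~\ref{s:sectors} uses this to shorten conjugators that lie in edge groups. Section~\ref{s:paths} studies paths in the complex on which $H$ acts, and Sections~\ref{s:main} and~\ref{s:no} contain the proofs of the theorems.

Several ingredients are borrowed. The machine is a small $S$-machine in the sense of \cite{SBR}. Writing its history in advance follows \cite{Ol,GW1}, and the quadratic estimate for periodic histories follows \cite{OS,GW1}. Theorem~\ref{t:no} hides information in power relations, as Darbinyan \cite{Da} did to obstruct embeddings in groups with solvable conjugacy problem.

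\begin{remark}[Word problems of prescribed complexity]
Theorem~\ref{t:main} also shows that every recursively enumerable language $\mathcal E\subset\{a,b\}^*$ is polynomial-time Turing equivalent to the word problem of a finitely presented group. Indeed, the relators $s_1ws_2w\cdots s_{20}w$, for $w\in\mathcal E$, satisfy $C'(1/6)$, and more than half of such a relator contains some $s_iws_{i+1}$. So Dehn's algorithm shows that the word problem of the group they define is equivalent to $\mathcal E$.
\end{remark}

We do not know whether the term $n^2$ can be removed from Theorem~\ref{t:main}, or whether $G$ can also be made malnormal, as it is in Wagner's embedding \cite{Wa}.

\section{Preliminaries}

We write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some constant $C$. Constants implicit in $O(\cdot)$ depend only on fixed presentations. The symbol $\equiv$ denotes equality of words. In Sections~\ref{s:group}--\ref{s:main}, algorithms may consult an oracle for the word problem of $G$.

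Besides Bass--Serre theory, we use four known results.

\smallskip\noindent\textbf{(A)} A finitely generated, recursively presented group $G$ embeds in a finitely presented group $Q$ \cite{Hi}. If the word problem of $G$ is in $\NP$, then $Q$ can be chosen with polynomially bounded Dehn function \cite{BORS}.

\smallskip\noindent\textbf{(B)} Right-angled Artin groups have at most quadratic Dehn functions, at most linear conjugator length functions, and polynomial-time conjugacy problems; see \cite{CGW,BRS}.

\smallskip\noindent\textbf{(C)} Consider a polygon of groups over a regular right-angled hyperbolic $50$-gon $P$. Suppose that in each vertex group the two edge groups intersect in the face group. Then all these groups embed in the colimit. The colimit acts on a CAT$(-1)$ polygonal complex $\X$ with strict fundamental domain $P$ and with the given groups as stabilisers \cite[II.12.28--29]{BH}. Vertex links are simple bipartite graphs, so two consecutive edges lie on at most one face.

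\smallskip\noindent\textbf{(D)} In such a complex, a non-empty closed edge path either backtracks or has a subpath consisting of $47$ consecutive edges of a face. This is Greendlinger's lemma; see \cite[Theorem~9.4]{MW}.

\smallskip
The next lemma is standard; compare \cite[Lemma~8.1]{OS}.

\begin{lemma}\label{l:power}
Let $u,v,w$ lie in a free group. Either $u^{-m}wv^m=w$ for all $m$, or $|m|=O(|u|+|v|+|w|+|u^{-m}wv^m|)$ for all $m$.
\end{lemma}

\begin{proof}
Put $v_1=wvw^{-1}$ and suppose $v_1\ne u$. If $u$ and $v_1$ commute, then $|u^{-m}v_1^m|=|(u^{-1}v_1)^m|\ge|m|$. Otherwise their axes overlap in less than the sum of their translation lengths. So for $|m|>|u|+|v_1|$ the reduced words $u^m$ and $v_1^m$ share a prefix of length at most $|u|+|v_1|$, whence $|u^{-m}v_1^m|\ge2|m|-2(|u|+|v_1|)$.
\end{proof}

Fix $G=\langle X\rangle$ and $Q=\langle Y\mid R\rangle$ as in (A), with $X\subset Y$. Let $E$ be the disjoint union of copies of $X$, $Y$ and $R$. Define homomorphisms $\phi,\phi'\colon F(E)\to F(Y)\times F(Y)$ and $\omega\colon F(E)\to F(X)$ by
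\[
\begin{array}{c|ccc}
 & x\in X & y\in Y & r\in R\\ \hline
\phi & (x,1) & 1 & 1\\
\phi' & 1 & (y,y) & (r,1)\\
\omega & x & 1 & 1
\end{array}
\]
Call $\nu\in F(E)$ \emph{valid} if $\phi(\nu)=\phi'(\nu)$. The image of $\phi'$ is Mihailova's fibre product \cite{Mi}.

\begin{lemma}\label{l:valid}
If $\nu$ is valid, then $\omega(\nu)=1$ in $G$. Conversely, a word $w\in F(X)$ of length $n$ that is trivial in $G$ is $\omega(\nu)$ for a valid $\nu$ of length $O((\dehn_Q(n)+n)^2)$.
\end{lemma}

\begin{proof}
We have $\phi(\nu)=(\omega(\nu),1)$, and the two coordinates of $\phi'(\nu)$ agree in $Q$. For the converse, a van Kampen diagram expresses $w$ as a product of $N\le\dehn_Q(n)$ conjugates of relators, with conjugators of length $O(N+n)$. Let $\nu$ be $w$, spelt in the copy of $X$, followed by this product, spelt in the copies of $Y$ and $R$.
\end{proof}

\section{The machine}\label{s:machine}

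The \emph{states} of the machine are $*$, $\circ$ and the letters $e\in E$. There are three tapes, holding elements of $K_1=F(E)$, $K_2=F(Y)\times F(Y)$ and $K_3=F(E)$. A \emph{configuration} $c$ consists of a state and a triple $(a,d,b)\in K_1\times K_2\times K_3$, and $|c|=|a|+|d|+|b|$.

The \emph{rules} form the edge set $\Theta$ of a graph $\Sigma$ whose vertices are the states. They are as follows, where $e$ ranges over $E$.
\[
\begin{array}{lll}
\text{sweep} & \text{loop at }* & (a,d,b)\mapsto(ae,\ \phi(e)^{-1}d\,\phi'(e),\ e^{-1}b)\\
\text{sweep} & \text{loop at each other state} & (a,1,b)\mapsto(ae,1,e^{-1}b)\\
\text{gate} & \text{from }\circ\text{ to each other state} & (1,1,b)\mapsto(1,1,b)\\
\text{write} & \text{loop at }* & (a,1,1)\mapsto(ae,1,1)\\
\text{output} & \text{from }e\text{ to }\circ & (a,1,1)\mapsto(ae,1,1)
\end{array}
\]
An entry $1$ means that the rule \emph{locks} that tape: it applies only if the tape is empty. We call gates \emph{left locks}, and we call writes and outputs \emph{right locks}. Rules may be applied backwards. The \emph{history} of a computation is the path it follows in $\Sigma$, regarded as an element of $F(\Theta)$. We identify a word in the sweeps at one state, or in the writes, with the corresponding word in $F(E)$.

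Define $\psi\colon F(\Theta)\to F(X)$ by sending the output rule for $e$ to $\omega(e)$ and all other rules to $1$. The gates form a star in $\Sigma$, so do the outputs, and the other rules are loops. Hence:

\smallskip\noindent$(\dagger)$ \emph{If a path in $\Sigma$ has no left locks, or no right locks, then deleting its loops and reducing leaves a path of length at most $2$ with the same image under $\psi$. That path is empty if the original path was closed.}
\smallskip

The \emph{empty configuration} is $(1,1,1)$ in state $*$. A configuration is \emph{accepted} if some computation joins it to the empty configuration. Let $\Lambda=\pi_1(\Sigma,*)<F(\Theta)$, and let $Z<\Lambda$ consist of the histories of closed computations at the empty configuration.

\begin{lemma}\label{l:machine}\leavevmode
\begin{enumerate}
\item To each configuration $c$ one can assign, in polynomial time, a word $\Psi(c)\in F(X)$ of length at most $|c|$, so that $\psi(k)=\Psi(c)^{-1}\Psi(c')$ in $G$ for every computation from $c$ to $c'$ with history $k$.
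\item Configurations of the form $(a,1,1)$ or $(1,1,b)$ are accepted. From any accepted $c$ one can find, in polynomial time, a computation of length $O(|c|^2+1)$ to the empty configuration.
\item We have $\psi(Z)=1$ in $G$. For each valid $\nu$ there is $z\in Z$ of length $O(|\nu|^2)$ with $\psi(z)=\omega(\nu)^{-1}$ in $F(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $\Psi(c)=1$ if the state is $*$ and $d=\phi(b)\phi'(b)^{-1}$. Otherwise put $\Psi(c)=\omega(ab)$. Sweeps preserve both this dichotomy and the product $ab$. Writes apply only in the first case and stay there. The output rule for $e$ multiplies $\Psi$ on the right by $\omega(e)$. A gate can pass between the two cases only at a triple $(1,1,b)$ with $b$ valid, and then $\omega(b)=1$ in $G$.

(ii) Suppose that the state is $\circ$ and $d=1$. Sweep until $a=1$, take the gate to $e$, sweep until $b=1$, and apply the output rule. This replaces $ab$ by $abe$ in $O(|c|+1)$ steps. The reverse route replaces $ab$ by $abe^{-1}$. So we can erase $ab$ in quadratically many steps and then take the gate to $*$. A configuration of either stated form can be brought to state $\circ$ by a sweep and a gate, except for $(a,1,1)$ in state $*$, which is erased by writes.

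Now take a computation from an accepted $c=(a,d,b)$ to the empty configuration. Its initial run of sweeps ends at a configuration of one of these two forms. The history of that run is therefore $a^{-1}$ or $b$, and we can try both.

(iii) The first claim follows from (i). For the second, write $\nu$ on tape~1 and sweep by $\nu^{-1}$. As $\nu$ is valid, this gives $(1,1,\nu)$. Pass to $\circ$ and erase $\nu$ as in (ii).
\end{proof}

\section{The group $H$}\label{s:group}

Each rule $\theta$ acts on tape $j$ by $w\mapsto l_j(\theta)^{-1}w\,r_j(\theta)$. The \emph{multipliers} $l_j(\theta),r_j(\theta)$ are read from the table and are trivial on locked tapes. Note that $l_1$ and $r_3$ are always trivial. We add a fourth tape, never locked, with $K_4=G$, $l_4=1$ and $r_4=\psi$. The \emph{tape groups} are the multiple HNN extensions
\[
T_j=\langle K_j,\Theta\mid[\theta,K_j]=1\text{ if $\theta$ does not lock tape }j\rangle .
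\]
Thus $T_1,T_2,T_3$ are right-angled Artin groups and $T_4=G\times F(\Theta)$. Killing $\Theta$ retracts $T_j$ onto $K_j$. Killing $K_j$ gives a map $\pi\colon T_j\to F(\Theta)$ with two sections,
\[
\lambda_j(\theta)=\theta\,l_j(\theta),\qquad\rho_j(\theta)=\theta\,r_j(\theta).
\]
Identifying $\rho_j(h)$ with $\lambda_{j+1}(h)$ for $h\in\Lambda$, we form the \emph{units}
\[
S=T_1*_\Lambda T_2*_\Lambda T_3,\qquad S^+=S*_\Lambda T_4 .
\]
A unit has two unused copies of $\Lambda$ at its ends. They are the images of $\lambda=\lambda_1$ and of $\rho$, where $\rho=\rho_3$ in $S$ and $\rho=\rho_4$ in $S^+$.

Place $S^+$ at one vertex of $P$ and a copy of $S$ at each of the other $49$. Along the edges of $P$, alternately identify the $\lambda$-ends and the $\rho$-ends of the adjacent units. Let $H$ be the resulting quotient of the free product of the units. So $H$ is made from a circle of tape groups, and neighbours meet at a \emph{joint}, where they share a copy of $\Lambda$.

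The maps $\pi$ combine to give $\pi\colon H\to F(\Theta)$. A maximal tree in $\Sigma$ gives a basis of $\Lambda$ and a retraction $F(\Theta)\to\Lambda$. Let $\bar\pi\colon H\to\Lambda$ be the composite. We generate each $T_j$ by $\Theta$, the standard generators of $K_j$, and the elements $\lambda_j(f),\rho_j(f)$ for $f$ in the basis. Then $\bar\pi$ does not increase word length.

\begin{proposition}\label{p:fp}
The group $H$ is finitely presented. If $\dehn_Q$ is polynomially bounded, then null words in the tape groups have polynomially bounded area in $H$.
\end{proposition}

\begin{proof}
Replacing $G$ by $F(X)$ in the definition of $T_4$ gives a finite presentation. Let $z\in Z$. Then $\lambda_j(z)=\rho_j(z)$ in $T_j$ for $j\le3$. Going round the circle gives $\lambda_4(z)=\rho_4(z)$, that is, $\psi(z)=1$. By (B), this derivation has area $O(|z|^2)$. By Lemmas~\ref{l:valid} and~\ref{l:machine}(iii), every relation of $G$ of length $n$ arises in this way, with $|z|=O((\dehn_Q(n)+n)^4)$. Both claims follow.
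\end{proof}

\subsection*{Words in a unit}
A word of length $n$ in a unit is a product of $O(n)$ syllables, possibly empty, with consecutive syllables in adjacent tape groups. Suppose a syllable is entered and left through the same joint and lies in the group of that joint. Then it equals the copy of its image under $\bar\pi$, and we can move it to the neighbouring tape without increasing length. Deciding whether this happens is an instance of the word problem in a tape group.

So $O(n)$ such steps produce a reduced form of length at most $n$, in polynomial time. They also produce a cyclically reduced form, with a conjugator of length $O(n^2)$. In particular, the area bound in Proposition~\ref{p:fp} extends to null words in the units.

\subsection*{Sectors}
A \emph{sector} consists of a tape $j$ and an ordered pair $\iota,\iota'\in\{\lambda_j,\rho_j\}$. It is \emph{folded} if $\iota=\iota'$, and \emph{straight} otherwise. We say that $k\in F(\Theta)$ \emph{carries} the content $w\in K_j$ to $w'\in K_j$ if
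\[
\iota(k)^{-1}w\,\iota'(k)=w'\quad\text{in }T_j.
\]
Suppose $k$ is reduced. By Britton's lemma, this equation says that the content changes by the multipliers, one rule at a time, and is trivial whenever a rule locks the tape. So a straight sector runs tape $j$ of the machine on $w^{\pm1}$. In a folded sector the content is conjugated, so if $w\ne1$ then no rule in $k$ locks the tape. On tape~4 the effect of $k$ depends only on $\psi(k)\in G$.

The \emph{trace} of a word is the smallest subtree of the Cayley tree of $F(\Theta)$ containing the images under $\pi$ of its prefixes.

\begin{lemma}\label{l:bridge}
Suppose $\iota(h)\,t'=t\,\iota'(h')$ in $T_j$, where $t,t'$ are words and $h,h'\in F(\Theta)$. Let $U,U'$ be subtrees containing the traces of $t,t'$, with $U\cap hU'=\emptyset$. Let the shortest path from $U$ to $hU'$ run from $\alpha$ to $h\beta$, with label $k$. Put $\alpha'=\pi(t)^{-1}\alpha$ and $\beta'=\pi(t')^{-1}\beta$. Then $h\equiv\alpha k\beta^{-1}$ and $h'\equiv\alpha'k\beta'^{-1}$ as reduced words, the elements
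\[
w=\iota(\alpha)^{-1}t\,\iota'(\alpha'),\qquad w'=\iota(\beta)^{-1}t'\iota'(\beta')
\]
lie in $K_j$, and $k$ carries $w$ to $w'$.
\end{lemma}

\begin{proof}
The geodesics from $1$ to $h$ and from $\pi(t)$ to $h\pi(t')$ both contain the shortest path, which gives the factorisations. The word $\iota(h)t'\iota'(h')^{-1}t^{-1}$ defines a closed path in the Bass--Serre tree of $T_j$, and that tree maps to the Cayley tree. Exactly two steps of the closed path lie over each edge of the shortest path, one from $\iota(h)$ and one from $\iota'(h')$. They must traverse the same edge. Comparing the endpoints of the two lifts gives $w,w'\in K_j$, and the hypothesis then reads $\iota(k)w'=w\,\iota'(k)$.
\end{proof}

A unit retracts onto each of its tape groups $T_j$: map the other factors by $\pi$, followed by the section that faces them. Similarly $S^+$ retracts onto $S$. If $\lambda(h)=\rho(h')$ with $h,h'\in\Lambda$, then $\pi$ shows that $h=h'$, and the retractions show that $h\in Z$. Conversely $\lambda=\rho$ on $Z$, in $S^+$ as well as in $S$, because $\psi(Z)=1$ in $G$.

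Thus we have a polygon of groups with face group $Z$ to which (C) applies. In particular $G$ embeds in $H$, and $H$ acts on a complex $\X$.

A \emph{corner} is an element $(\lambda(h)^{-1}\rho(h'))^{\pm1}$ of a unit, with $h,h'\in\Lambda$. For a given sign, the pair $(h,h')$ is unique up to left multiplication by $Z$. The same formula defines a \emph{copy} of the corner in every other unit.

\begin{lemma}\label{l:corner}
Given a word $s$ in a unit, with $N$ letters outside $X^{\pm1}$, one can decide in polynomial time whether $s=\lambda(h)^{-1}\rho(h')$ for some $h,h'\in\Lambda$. If so, one can find such $h,h'$ of length $O(N^2)$. One can also find a word for each copy of $s$ with at most $N$ letters outside $X^{\pm1}$ and at most $C_0N$ letters in $X^{\pm1}$, where $C_0\ge1$ is a constant.
\end{lemma}

\begin{proof}
Let $\bar s$ be the image of $s$ in $S$. It has length at most $N$. Let $U'$ be its trace, and suppose $\bar s=\lambda(h)^{-1}\rho(h')$. We claim that $h=k\beta^{-1}$, where $\beta\in U'$ and $k$ is the history of a computation from the empty configuration to some $c$ with $|c|=O(N)$.

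If $1\in hU'$, take $k$ empty. Otherwise retract to each of $T_1,T_2,T_3$ and apply Lemma~\ref{l:bridge}, with $t$ empty and $U=\{1\}$. This proves the claim. It also gives a formula for the contents of $c$ in terms of $\beta$ and $\bar s$, which we evaluate by retracting to $K_j$.

By Lemma~\ref{l:machine}(ii), after multiplying $h$ and $h'$ by an element of $Z$ we may replace $k$ by a history of length $O(N^2)$ computed from $c$. So there are $O(N+1)$ candidates for $h$, and $h'=h\pi(s)$. We test each of them.

The copies of $s$ are $\bar s$ in $S$ and $\bar s\,\psi(h')$ in $S^+$. By Lemma~\ref{l:machine}(i), $\psi(h')$ equals $\Psi(c)\,\psi(\beta^{-1}\pi(s))$ in $G$, a word of length $O(N)$.
\end{proof}

\section{Conjugators that lie in a joint}\label{s:sectors}

We want both to bound conjugators and to find them. Given an input of size $n$, we call an object \emph{listed} if it occurs on a list that a fixed algorithm produces from the input in polynomial time. We need not know which entry it is. Anything computed in polynomial time from boundedly many listed objects and an integer of polynomial magnitude is again listed.

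A non-constant closed walk in the circle of tapes gives a cyclic sequence of sectors, which we call a \emph{circuit}. Each visit to a tape contributes the sector given by its sides of entry and exit. In a circuit we require folded sectors to have non-trivial contents. Every circuit has a sector on one of the tapes $1,2,3$. Hence:

\smallskip\noindent$(\ddagger)$ \emph{If a reduced history acts on all the sectors of a circuit and has both left and right locks, then the sectors on tapes $1,2,3$ are straight. They therefore fall into complete triples, of which there is at least one, and each triple performs a computation.}

\begin{lemma}\label{l:short}
Suppose that a non-empty reduced path $k$ in $\Sigma$ carries the contents $w_i$ of a circuit to $w_i'$. Suppose that those $w_i,w_i'$ on tapes $1,2,3$ are listed and have length $O(n)$. Then some listed path $k'$ of length $O(n^2)$, with the same endpoints, carries every $w_i$ to $w_i'$.
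\end{lemma}

\begin{proof}
Call the joints on either side of a copy of tape~2 \emph{inner}.

\emph{Case 1: the circuit crosses no inner joint.} Every sector not on tape~4 is folded, lies on tape~1 or~3, and has trivial multipliers. So $k$ has no left locks or no right locks. The path given by $(\dagger)$ uses only rules from $k$, and it serves as $k'$.

In the remaining cases the circuit crosses an inner joint.

\emph{Case 2: $k$ consists of sweeps.} These are all at one state, so $k\in F(E)$. Some sector on tape~1 or~3 adjoins an inner joint. If it is straight, its two contents determine $k$, which has length $O(n)$.

If it is folded, then $k^{-1}w_ik=w_i'$ with $w_i\ne1$. So $k=c^mk_0$, where $c$ generates the centraliser of $w_i$, and $c,k_0$ are listed and of length $O(n)$. Each sector on tapes $1,2,3$ imposes on $m$ one or two equations $u^{-m}wv^m=w''$ in a free group, with coefficients of length $O(n)$. Tape~4 imposes no condition on $m$, since $\psi$ kills sweeps. By Lemma~\ref{l:power}, either $|m|=O(n)$ or we may replace $m$ by $0$.

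\emph{Case 3: $k$ has right locks but no left locks, or vice versa.} Consider the first alternative. All sectors on tapes~2 and~3 are straight. The circuit therefore contains a sector on tape~2 flanked by a sector on tape~1 and a straight sector on tape~3.

Write $k\equiv k_1k_2k_3$, where $k_1,k_3$ are maximal runs of sweeps. Tape~3 is empty at each right lock. So $k_1$ and $k_3$ are determined by its initial and final contents and have length $O(n)$. For the same reason there are no sweeps between consecutive right locks. Thus $k_2$ either has length at most $2$ or consists of writes. If it consists of writes, apply the argument of Case~2 to $k_2$, using the sector on tape~1.

The other alternative is the same with tapes~1 and~3 exchanged. There $k_2$ consists of at most two gates.

\emph{Case 4: $k$ has both kinds of lock.} Then $(\ddagger)$ applies. Somewhere in $k$ a left lock and a right lock are separated only by sweeps. At that left lock every triple has $a=d=1$, and $b$ is determined by those sweeps. So all the triples have the same configuration at that moment, and hence at all times. The initial and final configurations are accepted, by Lemma~\ref{l:machine}(ii). That lemma supplies a listed computation between them, through the empty configuration, with history $k'$ of length $O(n^2)$. By Lemma~\ref{l:machine}(i), $\psi(k')=\psi(k)$ in $G$, so $k'$ also acts correctly on tape~4.
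\end{proof}

\begin{lemma}\label{l:periodic}
In the setting of Lemma~\ref{l:short}, suppose that $k\equiv c^Nk_0$, with $N\ge2$ and $|c|,|k_0|=O(n)$. Then either $N=O(n)$, or $k_0$ carries every $w_i$ to $w_i'$.
\end{lemma}

\begin{proof}
If $c$ locks a sector, then the content just before any occurrence of $c$ is determined by $c$. As $N\ge2$, it follows that $c$ fixes that content. If $c$ does not lock a sector on tape $1$, $2$ or $3$, then Lemma~\ref{l:power} shows that $c$ fixes its content or $N=O(n)$.

So suppose that $c$ fixes all contents on tapes $1,2,3$. It remains to see that $\psi(c)=1$ in $G$. The path $c$ is closed. If it omits one kind of lock, use $(\dagger)$. Otherwise $c$ is the history of a closed computation by $(\ddagger)$, and Lemma~\ref{l:machine}(i) applies.
\end{proof}

\begin{proposition}\label{p:joint}
Consider a circuit with sectors $(\iota_i,\iota_i')$, for $1\le i\le m$. Let $t_i,t_i'$ be words in the corresponding tape groups, with $t_i\notin\iota_i(\Lambda)$ when the sector is folded. Suppose that there are $h_0,\dots,h_m\in\Lambda$ with
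\begin{equation}\label{e:joint}
\iota_i(h_{i-1})\,t_i'=t_i\,\iota_i'(h_i)\quad(1\le i\le m),\qquad h_m=h_0 .
\end{equation}
Suppose also that all of $t_i$, $t_i'$, $\pi(t_1\cdots t_i)$ and $\pi(t_1'\cdots t_i')$ are listed and have length $O(n)$. Then $u=t_1\cdots t_m$ is conjugate to $v=t_1'\cdots t_m'$ by a listed element of length $O(n^2)$.
\end{proposition}

\begin{proof}
For any solution of \eqref{e:joint}, the element $\iota_1(h_0)$ conjugates $u$ to $v$. Let $U,U'$ be the traces of $u,v$. Their vertices are listed and have length $O(n)$. If $U$ meets $h_0U'$, then $h_0\in UU'^{-1}$ and we are done.

Otherwise let the shortest path from $U$ to $h_0U'$ run from $\alpha_0$ to $h_0\beta_0$, with label $k$. Put $\alpha_i=\pi(t_1\cdots t_i)^{-1}\alpha_0$ and $\beta_i=\pi(t_1'\cdots t_i')^{-1}\beta_0$. Apply Lemma~\ref{l:bridge} to each equation, with the appropriate translates of $U$ and $U'$. We find that $h_i\equiv\alpha_ik\beta_i^{-1}$ and that $k$ carries
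\[
w_i=\iota_i(\alpha_{i-1})^{-1}t_i\,\iota_i'(\alpha_i)\quad\text{to}\quad w_i'=\iota_i(\beta_{i-1})^{-1}t_i'\,\iota_i'(\beta_i).
\]
Retracting to $K_j$ shows that these contents are listed and have length $O(n)$.

Since $h_i\in\Lambda$, the word $k$ is a path in $\Sigma$, and every $\alpha_i$ is a path from $*$ to its initial state. If a folded sector had $w_i=1$, we would get $t_i=\iota_i(\alpha_{i-1}\alpha_i^{-1})\in\iota_i(\Lambda)$, which is excluded. So Lemmas~\ref{l:short} and~\ref{l:periodic} apply. If a path $k'$ has the same endpoints as $k$ and carries each $w_i$ to $w_i'$, then the elements $\alpha_ik'\beta_i^{-1}\in\Lambda$ satisfy \eqref{e:joint}, except perhaps for $h_m=h_0$.

If $\pi(u)=1$, then $\pi(v)=1$, so $\alpha_m=\alpha_0$ and $\beta_m=\beta_0$. Lemma~\ref{l:short} then finishes the proof.

If $\pi(u)\ne1$, then $\alpha_0$ and $\alpha_m$ are distinct prefixes of $h_0$. So $k$ occurs in $h_0$ at two positions, a distance $p=O(n)$ apart. If $|k|<2p$, then $|h_0|=O(n)$. Otherwise $k\equiv c^Nk_0$, with $N\ge2$, $|k_0|<|c|=p$ and $\alpha_0^{-1}\alpha_m=c^{\pm1}$. The condition $h_m=h_0$ reads $k^{-1}c^{\pm1}k=\beta_0^{-1}\beta_m$, which does not depend on $N$. By Lemma~\ref{l:periodic} we may take $N=O(n)$, so $|h_0|=O(n^2)$. Finally, the elements that conjugate $\pi(u)$ to $\pi(v)$ in $F(\Theta)$ form a coset of a cyclic group. Those of length $O(n^2)$ can all be listed.
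\end{proof}

\section{Paths in $\X$ and the Dehn function of $H$}\label{s:paths}

Call an edge path in $\X$ \emph{reduced} if it does not backtrack and has no subpath consisting of $30$ consecutive edges of a face. Distances are measured in the $1$-skeleton. Geodesics are reduced, and reduced paths are embedded by (D).

\begin{lemma}\label{l:thin}
Let $p_1p_2p_3p_4$ be a closed path with each $p_i$ reduced. Call a face \emph{good} if at least two of the $p_i$ each have a pair of consecutive edges on it. Then every edge of $p_i$ lies on another $p_j$ or on a good face. In particular, the length of a reduced path is at most $51$ times the distance between its endpoints.
\end{lemma}

\begin{proof}
By (D) we can shrink the closed path to a point by deleting backtracks and by replacing $47$ edges of a face with the other $3$. We claim that the path always has the form $p_1'q_1p_2'q_2p_3'q_3p_4'$, where $p_i'$ is a subpath of $p_i$ and each $q_i$ has at most three edges, all on good faces.

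Deleting a backtrack preserves this form, and the two deleted edges do not belong to the same $p_i'$. Of $47$ consecutive edges on a face, at least $38$ belong to the $p_i'$, and at most $29$ belong to any one of them. So the face is good and the subpath contains some $q_i$. We let the three new edges be the new $q_i$. This proves the claim. The first assertion follows, because every edge is eventually removed.

For the second, close up the reduced path with a geodesic of length $\ell$. There are at most $\ell$ good faces, since two consecutive edges determine a face.
\end{proof}

A \emph{path word} is a sequence $s_0,e_1,s_1,\dots,e_m,s_m$, where $e_1\cdots e_m$ is an edge path in $\partial P$ and the \emph{syllable} $s_i$ is a word in the unit at its $i$th vertex. It represents $s_0\cdots s_m\in H$. It defines the path in $\X$ whose $i$th edge is $s_0\cdots s_{i-1}e_i$. If it is closed in $\partial P$ and $m>0$, then its powers define a bi-infinite path, which we call its \emph{line}. A word of length $n$ gives a closed path word, based at any chosen vertex, with $O(n)$ edges and total syllable length $n$.

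\begin{lemma}\label{l:reduce}
In polynomial time one can convert such a path word into one with the same base vertex, representing the same element, whose path is reduced and whose total length is $O(n)$. After conjugating by a word of length $O(n^2)$ and changing the base vertex, one can arrange that it has no edges or that its line is reduced.
\end{lemma}

\begin{proof}
We use two moves, each of which decreases the number of edges. To control length we give each syllable a \emph{mass} $\mu$, initially its length. The total mass will not increase. Each syllable will always have at most $\mu$ letters outside $X^{\pm1}$ and at most $C_0\mu$ letters in $X^{\pm1}$.

At a backtrack, the syllable $s_i$ lies in the edge group. Replace it by the copy of $\bar\pi(s_i)$ in the neighbouring unit, and merge the three syllables, adding their masses.

Now suppose that $30$ consecutive edges lie on a face. Renumber so that their images in $P$ are $e_0,\dots,e_{29}$, with syllables $s_1,\dots,s_{29}$ between them. Write $h^{(e)}$ for the copy of $h\in\Lambda$ in the group of the edge $e$. The edges lie on a face exactly when their images run round $P$ and there are $h_i\in\Lambda$ with
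\[
s_i=\bigl(h_{i-1}^{(e_{i-1})}\bigr)^{-1}h_i^{(e_i)}\qquad(1\le i\le29).
\]
Here $h_i=h_0\pi(s_1\cdots s_i)$, and $s_1$ determines $h_0$ modulo $Z$. So Lemma~\ref{l:corner} lets us detect this situation and find $h_i$ of length $O(n^2)$.

Let $e_1',\dots,e_{20}'$ be the complementary arc, with the same initial vertex, and put $e_0'=e_0$ and $e_{21}'=e_{29}$. Since $\lambda$-edges and $\rho$-edges alternate, $e_i'$ has the same type as $e_i$. For $1\le i\le21$, let $s_i'$ be the copy of the corner $s_i$ in the unit between $e_{i-1}'$ and $e_i'$. Telescoping gives
\[
s_1\cdots s_{29}=s_1'\cdots s_{21}'\;\bar\pi(s_{22}\cdots s_{29})^{(e_{29})}.
\]
Make this replacement. Merge $s_1'$ with the preceding syllable, and the last two factors with the following one. Give $s_i'$ the mass of $s_i$, and give the last factor the masses of $s_{22},\dots,s_{29}$. Lemma~\ref{l:corner} shows that the bounds persist. This proves the first assertion.

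If the line is not reduced, then the offending subpath fits into one period, because the edges of a face have distinct images in $P$. So a move applies after a cyclic permutation. There are $O(n)$ moves, and each permutation costs $O(n)$ in the conjugator.
\end{proof}

\begin{corollary}\label{c:wp}
The word problem of $H$ reduces in polynomial time to that of $G$. A word of length $n$ that represents an element of a unit can be rewritten, in polynomial time, as a word of length $O(n)$ in that unit. If $\dehn_Q$ is polynomially bounded, then so is $\dehn_H$.
\end{corollary}

\begin{proof}
By (D), a reduced path word represents an element of the unit at its base vertex only if it has no edges. This gives the first two claims. Each of the $O(n)$ moves follows from $O(n^2)$ joint relations and boundedly many identities of length $O(n^2)$ in the units. When $\dehn_Q$ is polynomially bounded, these identities have polynomially bounded area by Section~\ref{s:group}. So does the null word in a unit that remains at the end.
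\end{proof}

\section{Proofs of Theorems \ref{t:main} and \ref{t:ann}}\label{s:main}

An element that fixes two vertices of $\X$ fixes the CAT$(-1)$ geodesic between them. It fixes every cell whose interior meets that geodesic, and hence fixes an edge path between the two vertices.

\subsection*{The subgroup $G$}
The group $G$ is a retract of $S^+$, so it is undistorted in $H$ by Corollary~\ref{c:wp}. Suppose $w^{-1}gw=g'$ with $g,g'\in G\smallsetminus\{1\}$. The map $\pi$ kills $G$ and is injective on the group of each joint. So $g$ and $g'$ fix no edge of $\X$, and no edge of the Bass--Serre tree of $S^+$. It follows first that $w\in S^+$, and then that $w\in T_4=G\times F(\Theta)$. The $G$-coordinate of $w$ conjugates $g$ to $g'$ and has length $O(|w|_H)$. Thus $G$ is conjugacy-undistorted. In particular $\CL_G\preceq\CL_H$, and the word and conjugacy problems of $G$ reduce to those of $H$.

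\subsection*{Conjugacy in $H$}
Let $u,v$ be words of total length $n$. Apply Lemma~\ref{l:reduce} to each, and if no edges remain, reduce cyclically in the unit. This takes polynomial time and uses conjugators of length $O(n^2)$. So we may assume that each of $u,v$ has length $O(n)$ and is one of the following:
\begin{itemize}
\item[(a)] a closed path word with reduced line;
\item[(b)] a cyclically reduced element of a unit, fixing no vertex of the tree of that unit;
\item[(c)] an element of a tape group.
\end{itemize}
An element of kind (a) fixes no vertex of $\X$, by Lemma~\ref{l:thin}. One of kind (b) fixes exactly one vertex, since it is not conjugate in its unit into an edge group. So if $w^{-1}uw=v$, then $u$ and $v$ are of the same kind, and in case (b) all of $u,v,w$ lie in one unit. We assume that such a $w$ exists.

\smallskip\emph{Kind (b).} The element $w$ takes the axis of $v$ in the tree of the unit to that of $u$. After multiplying $w$ by a power of $u$ and cyclically permuting $u$, we may suppose that it matches the initial edges. The reduced forms of $u$ and $v$ then satisfy \eqref{e:joint}. Proposition~\ref{p:joint} gives a listed conjugator of length $O(n^2)$.

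\smallskip\emph{Kind (a).} Let $p$ be the line of $u$, and let $q$ be the translate by $w$ of the line of $v$. Both are $u$-invariant. Let their periods have $m$ and $m'$ edges. Lemma~\ref{l:thin}, applied to long segments of $q$, gives $m'\le51m$.

Join $p$ to $q$ by a geodesic $\gamma$, and apply Lemma~\ref{l:thin} to the quadrilateral cut out by $u^{-N}\gamma$ and $u^N\gamma$. For large $N$ these two sides are far from any given edge of $q$. Hence every edge of $q$ lies on $p$, or on a face containing two consecutive edges of $p$.

Let $f_0,\dots,f_{m'}=uf_0$ be consecutive edges of $q$. Write $f_i=wg_i'e_i$, where $e_i$ is an edge of $P$, the $g_i'$ are prefixes of $v^2$, and $g_{m'}'=vg_0'$. Multiply $w$ by a power of $u$ so that $f_0$ lies on the first period of $p$, or on a face as above that meets it. Since $m'\le51m$, Lemma~\ref{l:thin} shows that all the $f_i$ are then accounted for by a bounded number of periods of $p$.

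We claim that $f_i=g_ie_i$ for a listed word $g_i$ of length $O(n)$. For an edge of $p$, take a prefix of a bounded power of $u$. If two consecutive edges of $p$ lie on a face, the syllable $s$ between them is a corner. We reach the other edges of that face by appending at most $50$ copies of $s^{\pm1}$, and these have length $O(n)$ by Lemma~\ref{l:corner}. This proves the claim. We choose $g_{m'}=ug_0$.

Now $h_i=g_i^{-1}wg_i'$ lies in the group of $e_i$, and $h_{m'}=h_0$. The elements $s_i=g_{i-1}^{-1}g_i$ and $s_i'=g_{i-1}'^{-1}g_i'$ lie in the unit between $e_{i-1}$ and $e_i$, and
\[
h_{i-1}s_i'=s_ih_i .
\]
By Corollary~\ref{c:wp}, $s_i$ and $s_i'$ are listed words of length $O(n)$ in that unit. Put both in reduced form, starting at the tape adjoining $e_{i-1}$ and finishing at the tape adjoining $e_i$. These forms describe geodesics in the tree of the unit, and $h_{i-1}$ takes the second to the first. So the displayed equation breaks up into equations of the form \eqref{e:joint}.

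No folded syllable lies in the group of its joint, because the forms are reduced and $q$ does not backtrack. The partial products have length $O(n)$ and are listed, because $s_1\cdots s_i=g_0^{-1}g_i$. Proposition~\ref{p:joint} therefore applies to $g_0^{-1}ug_0$ and $g_0'^{-1}vg_0'$. So $u$ and $v$ are conjugate by a listed element of length $O(n^2)$.

\smallskip\emph{Kind (c).} The element $u$ fixes an edge path in $\X$ from its own vertex to the $w$-translate of the vertex of $v$. Follow this path, and at each vertex follow a fixed geodesic in the tree of the unit. We obtain a sequence of elements from $u$ to $v$ in which consecutive terms are conjugate in a common tape group and the intermediate terms lie in joints. Applying $\bar\pi$ shows that each intermediate term is conjugate, in its joint, to the copy of $h=\bar\pi(u)$.

Form a graph whose vertices are $u$, $v$ and the copies of $h$ at the $151$ joints. Join two vertices when they are conjugate in a common tape group. We have shown that $u$ and $v$ are conjugate in $H$ if and only if they lie in the same component. All these elements have length $O(n)$. By (B), and because $T_4=G\times F(\Theta)$, there is a conjugator of length $O(n+\CL_G(O(n)))$.

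\subsection*{Conclusion}
The three cases give $\CL_H\preceq\CL_G+n^2$, which completes (i).

To decide conjugacy for kinds (a) and (b), test every word on the list, using Corollary~\ref{c:wp}. For kind (c), compute the graph, using (B) and an oracle for conjugacy in $G$. That oracle also solves the word problem of $G$. This proves (ii).

The first part of (iii) follows from (A) and Corollary~\ref{c:wp}. If the conjugacy problem of $G$ is in $\NP$, then so is its word problem, and hence so is the word problem of $H$. We have joined any conjugate pair in $H$ by a bounded chain of words of length $O(n)$. Each step is a conjugation by a word of length $O(n^2)$ or a conjugacy in $T_4$. Such a chain can be guessed and certified in polynomial time. This proves Theorem~\ref{t:main}. \qed

\begin{proof}[Proof of Theorem~\ref{t:ann}]
If $G$ has word problem in $\NP$ and $\CL_G$ is polynomially bounded, then $\dehn_H$ and $\CL_H$ are polynomially bounded, and so is $\Ann_H$ by \eqref{e:BC}. Conversely, let $G$ be conjugacy-undistorted in $\Gamma$, with $\Ann_\Gamma$ polynomially bounded. By \eqref{e:BC}, $\dehn_\Gamma$ and $\CL_\Gamma$ are polynomially bounded. The first puts the word problem of $G$ in $\NP$, and the second bounds $\CL_G$.
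\end{proof}

\section{Proof of Theorem \ref{t:no}}\label{s:no}

By Theorem~\ref{t:main}, it suffices to find a finitely generated group $G$, with conjugacy problem in $\PP$, that embeds in no $\Gamma$ with $\Ann_\Gamma\preceq f$. We may assume that $f$ is increasing. The notation of this section is independent of what precedes it.

\subsection*{The group}
Let $\mathcal E$ be a recursive set of positive integers, to be chosen later. Put $\varepsilon_i=1$ if $i\in\mathcal E$ and $\varepsilon_i=-1$ otherwise. Let $N_i$ be $2i$ plus the time a fixed algorithm takes to compute $\varepsilon_1,\dots,\varepsilon_i$. Let $p_i$ be the least prime above $N_i^4$, and let $L_i=\Z/p_i\rtimes(\Z/p_i)^\times$.

In $L_i$, let $k_{5i},k_{5i+1},k_{5i+2},k_{5i+3}$ be the translations by $1,N_i,N_i^2,\varepsilon_iN_i^3$. Let $k_{5N_i+4}\in L_i$ be multiplication by the least primitive root. All remaining $k_j$ are trivial. We give the letter $k_j$ length $j$.

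With this convention, the word and conjugacy problems of the $L_i$ are uniformly solvable in polynomial time. Given an input of length $n$, first test whether $N_i\le n$. If so, compute in $L_i$ directly. If not, only the four translations occur. A word of length at most $n$ in them is trivial only if its four exponent sums vanish, and all non-trivial translations are conjugate.

Let $\Phi=F(a,b,c)*F(a',b',c')$ and $V=\Phi*L_1*L_2*\cdots$. The word and conjugacy problems of $V$ are in $\PP$, by the usual algorithms for free products. Write $g\mapsto\bar g$ for the retraction $V\to\Phi$. For $j\ge1$ put
\[
A_j=a^j\,ba^jc\,a^{-j},\qquad B_j=a'^j\,b'a'^jk_jc'\,a'^{-j},
\]
and let $A=\langle A_j\rangle$ and $B=\langle B_j\rangle$. The Stallings graph of $A$ is an $a$-ray with a loop labelled $ba^jc$ at its $j$th vertex. That of $\bar B$ is the same in primed letters. So the $A_j$ and the $B_j$ are free bases, and the retraction is injective on $B$. Every non-empty reduced closed path goes round a loop, and the word $ba^jc$ can be read at only one vertex. Hence $A$ and $\bar B$ are malnormal in $\Phi$. They lie in different free factors. Define
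\[
G=\langle V,t\mid t^{-1}A_jt=B_j\ \ (j\ge1)\rangle .
\]
This group is generated by $\Phi$ and $t$.

\begin{lemma}
The conjugacy problem of $G$ is in $\PP$.
\end{lemma}

\begin{proof}
To test whether $g\in V$ lies in $A$ or $B$, read $\bar g$ in the Stallings graph to get the only candidate, and compare it with $g$. Removing a pinch does not increase the number of letters from $\Phi$, and it inserts only letters $k_j$ with $j$ at most that number. So Britton reduction and cyclic reduction take polynomial time.

Let $C,C'\in\{A,B\}$ and $g,g'\in V$, with $g\notin C$ if $C=C'$. We claim that at most one $h\in C$ satisfies $h'=g^{-1}hg'\in C'$, and that it can be found in polynomial time.

Suppose first that $C\ne C'$ or $\bar g\notin\bar C$. Uniqueness follows from the properties of $A$ and $\bar B$ noted above. Suppose $\bar h$ used a loop with $j>|\bar g|+|\bar g'|$. In the Cayley tree of $\Phi$, that subword of $[1,\bar h]$ would also lie on the geodesic $[\bar g,\bar h\bar g']$, which is labelled $\bar h'$. Both words would read it at the same vertex of the same graph, giving $C=C'$ and $\bar g\in\bar C$. So $\bar h$ uses no such loop, and likewise for $\bar h'$. We can therefore find $\bar h$ by intersecting two cosets of finitely generated subgroups, whose graphs have polynomial size.

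Now suppose that $C=C'$ and $\bar g\in\bar C$. If $h$ exists then $\bar g'\in\bar C$. After multiplying $g,g'$ on the right by elements of $C$, we may assume that $\bar g=\bar g'=1$ and $g\ne1$. Then $h'=h$, so $h$ conjugates $g$ to $g'$. The centraliser of $g$ in the free product $V$ is cyclic or lies in a conjugate of some $L_i$, so its image in $\Phi$ is trivial. Thus all conjugators have the same image $\bar h$, and we read it from the cyclically reduced forms. This proves the claim.

Let $u,v$ be cyclically reduced and involve $t$. By Collins' lemma \cite[IV.2.5]{LS}, if they are conjugate then suitable cyclic permutations are conjugate by some $h\in A\cup B$. Their first syllables impose an equation as in the claim. So there are polynomially many candidates to test.

Finally let $u,v\in V\smallsetminus\{1\}$. The claim, with $g=g'$, shows that no non-trivial element fixes two edges of the Bass--Serre tree. So $u$ and $v$ are conjugate in $G$ exactly when they are conjugate in $V$, or are conjugate in $V$ to $h$ and $t^{-1}ht$, in some order, for some $h\in A$. By malnormality, such an $h$ is determined up to conjugacy in $A$. We find it by reading the cyclic reduction of $\bar u$ or $\bar v$ in the graph of $A$.
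\end{proof}

\subsection*{The obstruction}
Suppose that $G<\Gamma$, with $\Gamma$ finitely presented and $\Ann_\Gamma\preceq f$. By \eqref{e:BC}, $\dehn_\Gamma\preceq f$ and $\CL_\Gamma\preceq f$. The elements $k_{5i},\dots,k_{5i+3}$ are given by explicit words of length $O(i)$, and $k_{5i}$ is conjugate to $k_{5i+1}$. By exhaustive search, find $w\in\Gamma$ with $w^{-1}k_{5i}w=k_{5i+1}$. Then
\[
w^{-1}k_{5i+2}\,w=w^{-1}k_{5i}^{N_i^2}\,w=k_{5i+1}^{N_i^2}=k_{5i+3}^{\varepsilon_i}.
\]
So $i\in\mathcal E$ if and only if $w^{-1}k_{5i+2}\,w=k_{5i+3}$, and a second exhaustive search decides this.

Both searches are bounded in terms of $f$, $i$ and constants depending on the embedding. Hence there is a recursive function $f^*$, depending only on $f$, such that this procedure decides whether $i\in\mathcal E$ in at most $f^*(i)$ steps for all large $i$. By diagonalisation there is a recursive set that admits no such procedure. Taking $\mathcal E$ to be that set completes the proof. \qed

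\end{document}
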